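\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\la}{\lessapprox}

\begin{document}

\title{Propagation of chaos for the three-dimensional Coulomb force with vanishing noise}
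\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the three-dimensional Vlasov--Poisson equation from $N$ point particles that interact through the Coulomb or the Newton force, without cut-off. The particles are subject to a velocity diffusion $\nu_N\to0$, which may be as small as $N^{-\delta}$ for any $\delta<1$. The marginals converge in total variation on every finite time interval, at an algebraic rate whose exponent does not depend on the interval. The same holds in all dimensions $d\ge2$ for forces bounded by $|x|^{-\alpha-1}$ with $\alpha<(d-1)/2$, as long as the Vlasov solution is regular. The proof kills the Liouville dynamics at an entropy threshold, bounds all marginals of the killed law through Morawetz estimates on conditional cumulants, and then shows that the threshold is rarely reached. The noiseless dynamics is not covered.
\end{abstract}

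\tableofcontents

\section{Introduction}

The Vlasov--Poisson equation is meant to describe a large number of point charges, or point masses, that move according to Newton's laws. To justify it, one has to prove propagation of chaos: particles that start independent remain nearly independent, although the force between two of them is unbounded.

For Lipschitz forces this is classical \cite{McKean,BH,Dob}. Mildly singular forces were treated in \cite{HJ}, and bounded forces in \cite{JW}. The three-dimensional Coulomb force can be handled if it is cut off at an $N$-dependent distance \cite{LaPi,HLP}, down to nearly $N^{-5/12}$ in \cite{FP}. Without cut-off, the duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers locally square-integrable forces. Duerinckx and Jabin \cite{DJ} extended it to a slightly larger class that contains the two-dimensional Coulomb force. Neither result needs noise. Nam and Nguyen \cite{NN} combined the duality method with Morawetz estimates and reached all forces bounded by $|x|^{-\alpha-1}$ with $\alpha<(d-1)/2$, in the presence of a vanishing noise $N^{-\delta}$, $1/2<\delta<1$. The three-dimensional Coulomb force is the endpoint of this range, and they leave it open.

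When the noise is \emph{fixed} and the force is \emph{repulsive}, more is known. Building on the weighted BBGKY estimates of Bresch, Jabin and Soler \cite{BJS}, Feng and Wang \cite{FW} derived the three-dimensional Vlasov--Poisson--Fokker--Planck equation for short times. Jiang and Wu \cite{JiWu1,JiWu2} obtained convergence in total variation for repulsive Riesz potentials with $\alpha<d/2$, first for short times and then on any interval $[0,T]$. Their rate on $[0,T]$ is $N^{-\gamma}$, with $\gamma$ exponentially small in $T$, and their constants depend on the noise.

In this paper we reach the three-dimensional Coulomb force, with either sign and for all times, in the vanishing noise regime of \cite{NN}. The limit is thus the Vlasov--Poisson equation itself.

\subsection{Newton and Vlasov equations}

Let $\DD=\RR^d\times\RR^d$. We consider particles $z_i=(x_i,v_i)\in\DD$ that evolve by
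\begin{equation}\label{Nsys}
dx_i=v_i\,dt,\qquad dv_i=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j)\,dt+\sqrt{2\nu}\,dW_i,\qquad 1\le i\le N,
\end{equation}
with independent Brownian motions $W_i$, a diffusion coefficient $\nu=\nu_N>0$, and initial law $f_0^{\otimes N}$. The force satisfies one of the following two conditions.
\begin{itemize}
\item[(S)] $d\ge2$, $K$ is measurable, and $|K(x)|\le C_K(1+|x|^{-\alpha-1})$ with $0\le\alpha<(d-1)/2$.
\item[(C)] $d=3$ and $K=-\nabla w$, where $w\in C^2(\RR^3\setminus\{0\})$ is even and $|\nabla^jw(x)|\le C_K|x|^{-1-j}$ for $j=0,1,2$. In this case we set $\alpha=1$.
\end{itemize}
Condition (C) includes $K(x)=\pm x/|x|^3$. By Girsanov's theorem, \eqref{Nsys} has a solution, unique in law, up to the first collision. We write $F_N(t)$ for the law of $(z_1,\dots,z_N)(t)$ on the event that no collision has occurred by time $t$, and $F_{N,k}(t)$ for its $k$-particle marginal.

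The mean-field equation is
\begin{equation}\label{VFP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\nu\Delta_vf,\qquad E=K\star\rho_f,\qquad\rho_f=\int f\,dv,\qquad f(0)=f_0 .
\end{equation}
For $\nu=0$ it is the Vlasov equation.

\subsection{Main results}

We assume that $f_0\in C^2_c(\DD)$ is a probability density and that, for a small $\epsilon>0$,
\begin{equation}\label{data}
|\nabla f_0|+|\nabla^2f_0|\le Cf_0^{1-\epsilon}.
\end{equation}
For $f_0\in C_c^\infty$ this follows from $\nabla(f_0^{\epsilon/2})\in L^\infty$, which is the type of condition imposed in \cite{NN}. Indeed, around a point where $f_0=s$ we then have $f_0\le Cs$ on a ball of radius $s^{\epsilon/2}$, and we can interpolate with a derivative of high order.

\begin{theorem}[Validity of the Vlasov equation]\label{theo-main}
Let $K$ satisfy {\rm(S)} or {\rm(C)}, and let $\delta\in(0,1)$. There are $\epsilon,c>0$, depending only on $d,\alpha,\delta$, with the following property. Assume \eqref{data}, and let $f$ be a compactly supported $C^2$ solution of the Vlasov equation on $[0,T]$ with datum $f_0$. Then for $N^{-\delta}\le\nu_N\le1$ and $1\le k\le N$,
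\begin{equation}\label{mainconv}
\sup_{t\in[0,T]}\|F_{N,k}(t)-f(t)^{\otimes k}\|_{L^1(\DD^k)}\le C\,(N^{-c}+k\nu_N),
\end{equation}
with $C$ independent of $N$, $k$ and $\nu_N$.
\end{theorem}

For $K(x)=\pm x/|x|^3$ and smooth compactly supported data, the solution $f$ exists for all times \cite{Pf,LP91}. Theorem \ref{theo-main} therefore gives the electrostatic and the gravitational Vlasov--Poisson equations on every finite interval. In case (S), it upgrades the weak convergence of \cite[Theorem 1.1]{NN} to convergence in total variation with a rate. Here, however, the admissible $\epsilon$ also depends on $\delta$.

We deduce Theorem \ref{theo-main} from an estimate that is uniform in the noise.

\begin{theorem}[Uniform comparison]\label{theo-unif}
Let $K$ satisfy {\rm(S)} or {\rm(C)}, and let $\delta\in(0,1)$ and $\mu>0$. There are $\epsilon,c>0$, depending only on $d,\alpha,\delta,\mu$, with the following property. Assume \eqref{data} and $N^{-\delta}\le\nu\le1$. Let $f$ be a bounded solution of \eqref{VFP} on $[0,T]$ with $E\in L^\infty(0,T;W^{2,\infty})$. Then a collision occurs before time $T$ with probability at most $CN^{-c}$. Moreover, for $t\le T$, $1\le k\le N$ and every function $\psi$ with $|\psi|\le1$,
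\begin{gather}
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{L^1(\DD^k)}\le C\big(N^{-c}+\sqrt{kN^{\mu-1}}\big),\label{unifconv}\\
\PP\Big(\Big|\frac1N\sum_i\psi(z_i(t))-\int\psi f(t)\Big|>N^{\mu-1/2}\Big)\le CN^{-c}.\label{empirical}
\end{gather}
The constant $C$ depends only on $K,\delta,\mu,T,f_0$ and the norm of $E$.
\end{theorem}

Even for fixed $\nu$, the attractive three-dimensional case appears to be new, as does an exponent $c$ that is independent of $T$. For fixed noise and repulsive forces, \cite{JiWu2} allows more general data and a larger range of $\alpha$.

The statement one would most like to have is Theorem \ref{theo-main} in case (C) with $\nu_N=0$. \emph{We do not prove it.} The parameter in which we expand is $(N\nu_N)^{-1/2}$, so the method stops at $\delta=1$. Heuristically, this is also where the external noise ceases to dominate the diffusion, of order $N^{-1}\log N$, that the particles generate among themselves. Coulomb forces in dimensions $d\ge4$ are not covered either.

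\subsection{Outline of the proof}

At the Coulomb endpoint, every dyadic scale between $N^{-1}$ and $1$ contributes equally to the pair correlation. One therefore expects the relative entropy of $F_N$ to be of order $\log N$, and we do not rely on compactness of cumulants as in \cite{BDJ,NN}. We work with the forward equation, and we allow an entropy $M=N^\mu$ with $\mu$ small.

\bigskip\noindent{\bf Killing.}
Let $g$ be a positive density close to $f$. We kill the particle system when its density exceeds $e^Mg^{\otimes N}$. This produces a sub-probability density $F\le2e^Mg^{\otimes N}$, and it remains to show that little mass is lost.

\bigskip\noindent{\bf Bounds on marginals.}
The first main step is the bound $F_k\le A^k$ for all marginals of $F$. We fix $k$ particles and expand the dependence on the others in cumulants $G_{k,n}$. A concentration argument gives $\|G_{k,n}\|_{L^2}\le M^CA^kN^{-n/2}$, pointwise in the $k$ fixed variables. The force exerted on the fixed particles involves $G_{k,1}$ tested against $K\notin L^2_{\rm loc}$. We control it by a Morawetz estimate along the backward $k$-particle diffusion. That estimate couples $G_{k,n}$ to $G_{k,n+1}$ with the small factor $(N\nu)^{-1/2}$, so finitely many cumulants suffice.

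\bigskip\noindent{\bf Entropy.}
Killing a mass $p$ at the threshold dissipates an entropy $Mp$. The second main step shows that the entropy produced by the interaction is at most $\frac12Mp+M^{1/2}$ on a short interval, up to terms handled by Gr\"onwall's inequality. We integrate the singular term in time with a two-particle corrector. Its Hilbert--Schmidt norm diverges with $N$, but its operator norm is small, and only the operator norm multiplies the entropy.

\bigskip
Several ingredients come from earlier work. Two-particle Morawetz multipliers for cumulants, and the phase mixing estimate behind \eqref{mixing}, were introduced in this problem in \cite{NN}; the multipliers go back to \cite{LP92}. Linear cumulants are used in \cite{PPS,BDJ}. Absorbing the velocity derivative of the hierarchy into the dissipation, in order to bound marginals geometrically, is the idea of \cite{BJS}. The comparison with a $k$-particle equation that retains the internal forces, and the removal of close initial pairs, appear in \cite{JiWu1,JiWu2}. Lemma \ref{lem-static} is an analogue of the level inequalities for global functions \cite{KLLM}, and Lemma \ref{lem-quad} is modelled on \cite{GLZ}.

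\bigskip\noindent{\bf Organization of the paper.}
Section \ref{sec-killed} defines the killed dynamics. Section \ref{sec-static} contains the static bounds on cumulants, and Section \ref{sec-mor} the Morawetz estimates and the bounds on marginals. Section \ref{sec-two} collects two-particle estimates, which are used in Section \ref{sec-ent} to bound the entropy. The theorems are proved in Section \ref{sec-final}.

\bigskip\noindent{\bf Notations.}
Until Section \ref{sec-visc}, $f$ is the solution in Theorem \ref{theo-unif}. We may assume that $N$ is large and $\mu$ is small. We set
\[
M=N^\mu,\qquad R=M^2,\qquad D=N^{2\epsilon},\qquad\sigma=N^{-(1-\delta)/2}\ge(N\nu)^{-1/2}.
\]
A constant $C$ in the exponent of $N,M,D$ or $L$ depends only on $d,\alpha,\delta$. Other constants may depend on the data, but not on $N,\nu,k$. We write $X\la Y$ for $X\le CM^CY$. Only finitely many exponents occur. We first fix $\mu$ so that every factor $M^C$ is at most $\sigma^{-1/4}$, and then $\epsilon$ so that every factor $D^C$ is at most $M^{1/2}$. Constants and powers of $\log N$ are absorbed into these factors.

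We write $\nabla_a=\nabla_{v_a}$ and $\omega_L(z)=e^{-\langle z\rangle/L}$ for $L\ge1$. The bracket $\langle\cdot,\cdot\rangle$ is the Lebesgue pairing. For a pair of particles $(a,b)$ we put $y=x_a-x_b$ and $u=v_a-v_b$, and a function of $(y,u)$ carries the subscript $ab$.

\section{The killed dynamics}\label{sec-killed}

In this section we define the density $F$ and derive the equations for its cumulants.

\subsection{Truncation and Morawetz weight}

Fix a smooth $\chi_0$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We define
\begin{align*}
&\text{in case (S):}&r&=N^{-3},&r_0&=2r,&K_N&=K\one_{|x|>r};\\
&\text{in case (C):}&r&=(ND)^{-1},&r_0&=N^{-3/4},&K_N&=-\nabla w_N,\quad w_N=\chi_0(2|x|/r)\,w .
\end{align*}
We write $K_{ab}=K_N(x_a-x_b)$. The truncation is removed in Section \ref{sec-final}. Let
\[
\varrho=(|y|^2+r^2)^{1/2},\qquad\sk=1+\varrho^{-(d+1)/2},\qquad\sm=1+\frac{|u|^2}{\langle u\rangle\,\varrho\,\langle y\rangle^2}.
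\]
Then $|K_N|\le C\sk\le N^C$, and $\sk$ is bounded in $L^1+L^\infty$ uniformly in $N$. For $|y|\le1$ we have $\int\sm^{-1}\omega_L\,dv_2\le C\varrho\,(L^d+\log N)$. Since $\int_{|y|\le1}\varrho^{-d}dy\le C\log N$, it follows that
\begin{equation}\label{km}
\sup_{z_1}\int\frac{\sk_{12}^2}{\sm_{12}}\,\omega_L(z_2)\,dz_2\le CL^C\log^2N .
\end{equation}
The weight $\sm$ is generated by the bounded multiplier
\[
\varphi(y,u)=\sum_{0\le j\le\log_2(2/r)}\frac{y}{(|y|^2+4^{-j})^{1/2}}\cdot\frac u{\langle u\rangle}.
\]
The $j$-th term contributes at least $4^{-j}(|y|^2+4^{-j})^{-3/2}|u|^2/\langle u\rangle$ to $u\cdot\nabla_y\varphi$. Keeping the term with $2^{-j}\approx\min(\varrho,1)$, we get
\begin{equation}\label{mult}
u\cdot\nabla_y\varphi\ge c\,(\sm-1),\qquad|\varphi|+|\nabla_u\varphi|+|\nabla_u^2\varphi|\le C\log N .
\end{equation}

\subsection{Reference density}

Let $\cL=v\cdot\nabla_x+E\cdot\nabla_v-\nu\Delta_v$. We call $dx=v\,dt$, $dv=E\,dt+\sqrt{2\nu}\,dW$ the \emph{mean-field diffusion}. Its stochastic flow $Z_t$ preserves volume. The first and second derivatives of $Z_t$ and $Z_t^{-1}$ are bounded by a deterministic constant, and $\langle z\rangle\le C(\langle Z_t^{-1}z\rangle+\sup|W|)$. A solution of $(\partial_t+\cL)\psi=0$ is given by $\psi(t,z)=\EE\,\psi(0,Z_t^{-1}z)$. In particular, $|\psi(0)|\le\omega_L$ implies $|\psi(t)|\le C\omega_{CL}$.

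Let $g$ be the probability density that solves
\[
(\partial_t+\cL)g=0,\qquad g(0)=(1-N^{-1})f_0+N^{-1}\omega_1/\|\omega_1\|_{L^1}.
\]
We write $g_a=g(t,z_a)$ and $P=g^{\otimes N}$.

\begin{lemma}\label{lem-g}
There is a constant $L_0$ such that, on $[0,T]$,
\begin{equation}\label{gbounds}
g+\frac{|\nabla g|^2}g+N|g-f|\le C\omega_{L_0},\qquad|\nabla g|+|\nabla^2g|\le CN^\epsilon g .
\end{equation}
Moreover, for all functions $\psi_1,\psi_2$ on $\DD$,
\begin{equation}\label{bilinear}
\iint\sk_{12}\,|\nabla g_1|\,|\psi_1(z_1)|\,g_2\,|\psi_2(z_2)|\,dz_1dz_2\le C\|\psi_1\|_{L^2(g)}\|\psi_2\|_{L^2(g)}.
\end{equation}
\end{lemma}

\begin{proof}
At $t=0$, \eqref{gbounds} follows from \eqref{data}, because $g(0)\ge c/N$ on the support of $f_0$. The representation formula propagates these bounds; for $|\nabla g|^2/g$ we use the Cauchy--Schwarz inequality under the expectation. For \eqref{bilinear}, apply the Cauchy--Schwarz inequality in $v_1$ and $v_2$, and then Young's inequality in $x$.
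\end{proof}

\subsection{The killed Liouville equation}

For $l\le N$, set
\[
\cI_l=\frac1{N-1}\sum_{a\ne b\le l}K_{ab}\cdot\nabla_a,\qquad\cL_l=\sum_{a\le l}\cL^{(a)}+\cI_l,
\]
where $\cL^{(a)}$ is $\cL$ acting on $z_a$. Thus $\cL_l$ describes $l$ particles that feel the mean field and one another. The Liouville operator of the truncated system is $\mathcal A_N=\sum_a(v_a\cdot\nabla_{x_a}-\nu\Delta_{v_a})+\cI_N$, and
\[
(\partial_t+\mathcal A_N)P=\cV P,\qquad\cV=\frac1{N-1}\sum_{a\ne b}(K_{ab}-E(x_a))\cdot\nabla_a\log g_a .
\]
By \eqref{gbounds}, $\Lambda:=2\|\cV\|_\infty\le N^C$. We define $F$ by
\begin{equation}\label{killed}
(\partial_t+\mathcal A_N)F=-\kappa,\qquad\kappa=\Lambda(F-e^MP)_++\lambda F,\qquad F(0)=f_0^{\otimes N}\,\one_{\min_{a\ne b}|x_a-x_b|\ge r_0}.
\end{equation}
The rate $\lambda$ penalizes strong encounters:
\begin{equation}\label{lambda}
\lambda=\frac1{M^{C_1}N^2}\sum_{a<b}\frac{\sk_{ab}^2}{\sm_{ab}},\qquad\text{with $C_1=C_1(d)$ such that}\quad\iint\frac{\sk_{12}^2}{\sm_{12}}\,\omega_R\otimes\omega_R\le M^{C_1-1}.
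\end{equation}
Such a $C_1$ exists by \eqref{km}.

The drift in \eqref{killed} is bounded and the nonlinearity is Lipschitz and monotone. Hence there is a unique solution, and it is symmetric. We have $F(0)\le4P$, and $2e^MP$ is a supersolution by the choice of $\Lambda$. Therefore
\begin{equation}\label{obstacle}
0\le F\le2e^MP,\qquad0\le\kappa\le N^CF .
\end{equation}
All the kinetic equations below have bounded drifts. Their solutions have square-integrable velocity gradients, and the usual energy identities hold for them; see \cite{Degond}.

\subsection{Cumulant equations}

We denote by $F_l$ and $\kappa_l$ the $l$-particle marginals of $F$ and $\kappa$. In particular, $F_0=\int F$ is the total mass. Define
\[
Q_b\psi=\psi-g_b\int\psi\,dz_b,\qquad Q_b^*\psi=\psi-\int\psi\,g_b\,dz_b .
\]
For $S=\{1,\dots,k\}$, $B=\{k+1,\dots,l\}$ and $l=k+n$, the \emph{conditional cumulants} are
\[
G_{k,n}=Q_BF_l,\qquad Q_B=\prod_{b\in B}Q_b .
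\]
We only use $l\le2M$ and $n\le n_1:=4+\lceil8/(1-\delta)\rceil$.

By \eqref{obstacle}, $|G_{k,n}|\le2^{n+1}e^Mg^{\otimes l}$. In every integral below that involves $F$ or a cumulant, the region where some $|z_a|>R$ therefore contributes $O(e^{-M^{3/2}})$. We call such terms \emph{negligible}, and we usually do not display them. In particular, \eqref{km} with $L=R$ can be used without a weight in such integrals.

Let $c_l=(N-l)/(N-1)$ and $e_l=c_lK_N\star\rho_g-E$. By \eqref{gbounds} and the choice of $r$, we have $|e_l|\le CN^{-1/2}$. Writing $F_{l+1}=Q_*F_{l+1}+g_*F_l$ in the BBGKY hierarchy, where $z_*$ is the last variable, we find
\[
(\partial_t+\cL_l)F_l=-\sum_{a\le l}\nabla_a\cdot\Big(c_l\int K_{a*}Q_*F_{l+1}\,dz_*+e_l(x_a)F_l\Big)-\kappa_l .
\]
The operator $Q_b$ commutes with $\partial_t+\cL^{(b)}$, and $Q_b\nabla_b=\nabla_b$. Applying $Q_B$ thus gives
\begin{equation}\label{eqG}
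(\partial_t+\cL_l)G_{k,n}=-\sum_{a\le l}\nabla_a\cdot j_a-\sum_{a\in B}\nabla_ag_a\cdot j_a'-[Q_B,\cI_l]F_l-Q_B\kappa_l,
\end{equation}
where, with $z_{\hat a}$ denoting all variables except $z_a$,
\begin{align*}
j_a&=c_l\int K_{a*}G_{k,n+1}\,dz_*+e_l(x_a)G_{k,n},\\
j_a'&=c_l\int K_{a*}G_{k,n}(z_{\hat a},z_*)\,dz_*+e_l(x_a)G_{k,n-1}(z_{\hat a}).
\end{align*}
To compute the commutator, note that for each pair $(a,b)$,
\[
Q_{B\setminus\{a,b\}}F_l=G_{k,n}+G^{ab},\qquad G^{ab}=\sum_{\emptyset\ne I\subset\{a,b\}\cap B}g^{\otimes I}\,G_{k,n-|I|}(z_{\hat I}).
\]
With the convention that $Q_b$ is the identity for $b\in S$, we obtain
\begin{equation}\label{comm}
[Q_B,\cI_l]F_l=\frac1{N-1}\sum_{a\ne b}\Big(Q_b\big(K_{ab}\cdot\nabla_aG^{ab}\big)-\one_{b\in B}\nabla_a\cdot\Big(g_b\int K_{ab}G_{k,n}\,dz_b\Big)\Big).
\end{equation}

\section{Static bounds on cumulants}\label{sec-static}

In this section we use only the symmetry of $F$ and $\kappa$, and \eqref{obstacle}. Put
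\[
A=2e\max(1,\|g\|_\infty),\qquad a_*=\max\Big(1,\ \sup_{k\le N,\,t\le T}A^{-k}\|F_k(t)\|_\infty\Big),\qquad Y_{k,n}=a_*A^kN^{-n/2}.
\]
By \eqref{obstacle}, $a_*\le2e^M$. We will prove in Section \ref{sec-mor} that $a_*=1$.

\begin{lemma}\label{lem-static}
Let $n\le n_1$ and $k+n\le2M$. For all $t$, all $z_S$ and all $I\subset B$,
\begin{equation}\label{level}
\sup_{z_I}\|G_{k,n}\|_{L^2(dz_{B\setminus I})}\la Y_{k,n-|I|}.
\end{equation}
Moreover, for $\pi\in\{F,\kappa\}$ and every function $\Theta$ with $|\Theta|\le1$,
\begin{equation}\label{level2}
\Big|\int\Theta\,G_{k,n}\,Q_B\pi_l\,dz_B\Big|\la Y_{k,2n}\,\pi_k(z_S)+\text{negligible}.
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. For $I\ne\emptyset$ we have
\[
G_{k,n}=\sum_{I'\subset I}(-1)^{|I\setminus I'|}g^{\otimes(I\setminus I')}\,G_{k+|I'|,\,n-|I|}(z_{S\cup I'},z_{B\setminus I}),
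\]
so \eqref{level} follows from the induction hypothesis.

Now fix $z_S$, and set $\xi=\|G_{k,n}\|_{L^2(dz_B)}$ and $\psi=Q_B^*(\Theta G_{k,n})$. Among the particles outside $S$, choose $n$ disjoint blocks of size $N'=\lfloor(N-k)/n\rfloor$. Let $U$ be the average of $\psi(z_{i_1},\dots,z_{i_n})$, where $i_j$ runs through the $j$-th block. By symmetry, the integral in \eqref{level2} equals $\int U\pi\,dz_{S^c}$.

We use Rosenthal's inequality in a Hilbert space \cite[Theorem 4.1]{Pinelis}: for $q\ge2$ and independent centered copies $X_i$ of $X$,
\[
\Big\|\frac1{N'}\sum_{i\le N'}X_i\Big\|_{L^q}\le Cq\big(N'^{-1/2}\|X\|_{L^2}+N'^{-1+1/q}\|X\|_{L^q}\big).
\]
Take $q=M^2$ and apply this to each block in turn, under $g^{\otimes(N-k)}$. When the first term is selected, the variable is absorbed into the Hilbert space. When the second term is selected, we take the supremum over that variable. This gives
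\[
\|U\|_{L^q}\la\sum_{I\subset B}N^{-(n+|I|)/2}\sup_{z_I}\|\psi\|_{L^2(g^{\otimes(B\setminus I)})}\la N^{-n/2}\xi+Y_{k,2n}.
\]
The integral of $|U|$ over $\{|U|>e\|U\|_{L^q}\}$ with respect to $g^{\otimes(N-k)}$ is at most $e^{1-q}\|U\|_{L^q}$. Hence, by \eqref{obstacle},
\[
\Big|\int U\pi\,dz_{S^c}\Big|\la\big(N^{-n/2}\xi+Y_{k,2n}\big)\big(\pi_k(z_S)+N^Ce^MA^ke^{-q}\big).
\]
For $\pi=F$ and $\Theta=1$ the left-hand side is $\xi^2$, and $F_k\le Y_{k,0}$. Thus $\xi\la Y_{k,n}$, which is \eqref{level} for $I=\emptyset$. Inserting this into the last display proves \eqref{level2}.
\end{proof}

\section{Morawetz estimates and bounds on marginals}\label{sec-mor}

The goal of this section is the following proposition. Let $\Phi_k$ be the solution of $(\partial_t+\cL_k)\Phi_k=0$ with $\Phi_k(0)=F_k(0)$.

\begin{proposition}\label{prop-marg}
We have $a_*=1$, that is, $F_k\le A^k$ for all $k$. Moreover, $F_2\le\Phi_2+M^C\sigma$.
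\end{proposition}

\subsection{Weighted estimates along the backward diffusion}

Let $\cT_l$ be the first-order part of $\cL_l$. Fix $k\le M$ and $t\le T$. If $k=0$, let $\phi=1$. If $k\ge1$, let $\phi(s,z_S)$ solve
\[
(\partial_s+\cT_k+\nu\Delta_v)\phi=0\quad\text{on }[0,t],
\]
where $\phi(t)$ is a probability density with $\|\phi(t)\|_\infty\le N^{Ck}$ and with variance at most $1$ in each coordinate. Each $\phi(s)$ is then a probability density.

The drift is divergence free and bounded by $N^C$. So each coordinate has variance at most $N^C$ under $\phi(0)$, and the entropy identity gives
\begin{equation}\label{fisher}
\nu\int_0^t\!\!\int\frac{|\nabla_v\phi|^2}\phi=\int\phi\log\phi\,(t)-\int\phi\log\phi\,(0)\le Ck\log N\la1 .
\end{equation}
For functions of $l$ particles we set $\sm_l=1+\sum_{a<b\le l}\sm_{ab}$ and
\[
\|G\|^2=\int_0^t\!\!\int\phi\,G^2\,dz\,ds,\qquad\|G\|_\pm=\|\sm_l^{\pm1/2}G\| .
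\]

\begin{proposition}\label{prop-mor}
For $n\le3$ we have $\|G_{k,n}\|_+\la Y_{k,n}$. Moreover,
\begin{equation}\label{dualF}
\int\phi F_k\,(t)\le\int\phi F_k\,(0)+M^C\sigma\,a_*A^k .
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $k$ from $G_{k,n}$ and $Y_{k,n}$, and we put
\[
X_n^2=\|G_n\|_+^2+\nu\|\nabla_vG_n\|^2,\qquad\xi_n=\frac{X_n}{Y_n},\qquad\zeta_n=\frac{\|G_n\|_+}{Y_n},\qquad\cK=\int_0^t\!\!\int\phi\,\kappa_k .
\]
These quantities are finite. Note that $Y_{n+1}=N^{-1/2}Y_n$.

\medskip\noindent\emph{Step 1: mass balance.}
The Cauchy--Schwarz inequality in $z_*$, \eqref{km} and \eqref{level} give, for the flux in the equation for $G_n$,
\begin{equation}\label{flux}
\|j_a\|\la\|G_{n+1}\|_++N^{-1/2}Y_n .
\end{equation}
Testing \eqref{eqG} for $n=0$ against $\phi$ and using \eqref{fisher}, we get
\begin{equation}\label{balance}
\int\phi F_k\,(t)+\cK\le\int\phi F_k\,(0)+M^C\sigma Y_0(1+\zeta_1).
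\end{equation}
In particular, $\cK\la Y_0(1+\sigma\zeta_1)$.

\medskip\noindent\emph{Step 2: the energy identity.}
Let $n<n_1$ and $G=G_n$, and let $\Sigma$ be the right-hand side of \eqref{eqG}. Set $\Theta=C(1+l^2)\log N-\sum_{a<b\le l}\varphi_{ab}$, with $C$ so large that $1\le\Theta\la1$. Then
\begin{equation}\label{energy}
\begin{aligned}
\frac d{ds}\int\phi\Theta G^2+2\nu\int\phi\Theta|\nabla_vG|^2
={}&\int\phi\,G^2\,(\cT_l+\nu\Delta_v)\Theta+2\nu\int G^2\,\nabla_v\phi\cdot\nabla_v\Theta\\
&+\frac1{N-1}\sum_{a\in S,\,b\in B}\int\Theta G^2K_{ab}\cdot\nabla_a\phi+2\int\phi\Theta G\,\Sigma .
\end{aligned}
\end{equation}
We integrate this over $[0,t]$. By \eqref{level} and \eqref{fisher}, the initial term and the second term on the right are $\la Y_n^2$.

By \eqref{mult}, $|\cI_l\Theta|\le M^2N^{-1}\sum_{a<b}\sk_{ab}$. So \eqref{mult} and Young's inequality yield
\[
(\cT_l+\nu\Delta_v)\Theta\le-c\,\sm_l+CM^3+\frac{CM^4}{N^2}\sum_{a<b\le l}\frac{\sk_{ab}^2}{\sm_{ab}} .
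\]
The first term produces $\|G\|_+^2$ on the left, and the second contributes $\la Y_n^2$. For the sum we distinguish two kinds of pairs.

If $\{a,b\}$ meets $B$, we use \eqref{km} and \eqref{level} with $I=\{a,b\}\cap B$. This gives
\begin{equation}\label{pairB}
\int\frac{\sk_{ab}^2}{\sm_{ab}}\,G^2\,dz_B\la Y_{n-|I|}^2\le N^{|I|}Y_n^2 ,
\end{equation}
so these pairs contribute $\la Y_n^2$. For the pairs inside $S$ we use the killing. By \eqref{level2} with $\pi=F$ we have $\int G^2dz_B\la Y_{2n}F_k$, and by \eqref{lambda},
\[
\frac1{N^2}\sum_{a<b\le k}\frac{\sk_{ab}^2}{\sm_{ab}}\,F_k\le M^{C_1}\kappa_k .
\]
These pairs therefore contribute $\la Y_{2n}\cK$.

For the third term in \eqref{energy}, \eqref{pairB} with $|I|=1$ gives
\[
\int\sk_{ab}G^2dz_B\la N^{1/2}Y_n\Big(\int\sm_{ab}G^2dz_B\Big)^{1/2}.
\]
By \eqref{fisher}, that term contributes $\la(N\nu)^{-1/2}Y_nX_n\le Y_nX_n$.

\medskip\noindent\emph{Step 3: the sources.}
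By \eqref{level} and \eqref{fisher}, $\|G\,\nabla_v\log\phi\|\la\nu^{-1/2}Y_n$. Hence, for any vector field $j$,
\[
\Big|\int_0^t\!\!\int\phi\Theta G\,\nabla_a\cdot j\Big|\la\nu^{-1/2}(X_n+Y_n)\|j\| .
\]
We apply this to $j_a$, using \eqref{flux}. We also apply it to the last term of \eqref{comm}, whose flux has norm $\la X_n/N$ by \eqref{km}.

The terms that are not divergences are paired with $\|G\|_+\le X_n$. Young's convolution inequality and \eqref{level} give
\[
\|\nabla_ag_a\cdot j_a'\|\la Y_n+N^{-1/2}Y_{n-1}=2Y_n .
\]
Next, each term of $K_{ab}\cdot\nabla_aG^{ab}$ has one of the three forms
\[
K_{ab}\,g_b\cdot\nabla_aG_{n-1}(z_{\hat b}),\qquad K_{ab}\cdot\nabla_ag_a\,G_{n-1}(z_{\hat a}),\qquad K_{ab}\cdot\nabla_ag_a\,g_b\,G_{n-2}.
\]
To bound these in $\|\cdot\|_-$, we integrate first in a variable on which the cumulant does not depend, and use \eqref{km}. Their images under $1-Q_b$ are bounded in $\|\cdot\|$ by Young's inequality. Thus
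\[
N^{-1}\|Q_b(K_{ab}\cdot\nabla_aG^{ab})\|_-\la N^{-1}\nu^{-1/2}X_{n-1}+Y_n ,
\]
with the convention $X_{-1}=0$. Finally, by \eqref{level2} with $\pi=\kappa$, the source $Q_B\kappa_l$ contributes $\la Y_{2n}\cK$.

\medskip\noindent\emph{Step 4: iteration.}
Collecting the bounds and dividing by $Y_n^2=Y_0Y_{2n}$, we obtain
\[
\xi_n^2\la1+\sigma\zeta_1+(1+\xi_n)\big(1+\sigma(\zeta_{n+1}+\xi_n+\xi_{n-1})\big).
\]
Therefore
\[
\xi_n\la1+\sigma(\zeta_1+\zeta_{n+1}+\xi_n+\xi_{n-1}),\qquad0\le n<n_1 .
\]
At the top level, $\sm_l\la r^{-1}\le N^3$ outside a negligible region, so $\zeta_{n_1}\la N^{3/2}$ by \eqref{level}. Let
\[
\bar\xi=\max_{n<n_1}\sigma^{(n-3)_+/2}\xi_n .
\]
Since $\zeta_n\le\xi_n$ and $\sigma^{(n_1-4)/2}\le N^{-2}$, we get $\bar\xi\la1+\sigma^{1/2}\bar\xi$. By the choice of $\mu$, this gives $\bar\xi\la1$, which is the first claim. The second follows from \eqref{balance}.
\end{proof}

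\subsection{Closing of the marginal bounds}

\begin{proof}[Proof of Proposition \ref{prop-marg}]
For $k>M$, \eqref{obstacle} gives $F_k\le2e^M\|g\|_\infty^k\le A^k$.

Let $1\le k\le M$. By the maximum principle, $\Phi_k\le\|f_0\|_\infty^k\le A^k/2$. Both $F_k$ and $\Phi_k$ solve the free Kolmogorov equation with a source $-\nabla_v\cdot J$, where $|J|\le N^Ca_*A^k$. The equation for $F_k$ has in addition the nonpositive source $-\kappa_k$.

Let $\gamma_\tau(z,\cdot)$ be the Gaussian kernel of the free equation. It is a probability density with $\|\nabla_a\gamma_\tau(z,\cdot)\|_{L^1}\le C(\nu\tau)^{-1/2}$. Take $\tau=\min(t,N^{-C_2})$ with $C_2$ large. Duhamel's formula gives
\[
(F_k-\Phi_k)(t,z)\le\int\gamma_\tau(z,\cdot)\,(F_k-\Phi_k)(t-\tau)+N^{-1}a_*A^k .
\]
If $\tau=t$, the integral vanishes. Otherwise, $\gamma_\tau(z,\cdot)$ is an admissible terminal datum for $\phi$ at time $t-\tau$. Since $\int\phi\,\Phi_k$ is constant in time, \eqref{dualF} bounds the integral by $M^C\sigma a_*A^k$. Thus
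\[
F_k\le\Phi_k+M^C\sigma a_*A^k .
\]
It follows that $a_*\le\max(1,\frac12+M^C\sigma a_*)$, so $a_*=1$.
\end{proof}

From now on we write $G_n=G_{0,n}$, and we use the norms above with $k=0$ and $t=T$. We have shown that
\begin{equation}\label{Gn}
\|G_n\|_+\la N^{-n/2},\qquad n\le3 .
\end{equation}

\section{Two-particle estimates}\label{sec-two}

The entropy estimate cannot afford a loss $M^C$ in its leading terms. In this section we bound those terms with losses $D^C$ only.

\subsection{Close encounters}

\begin{lemma}\label{lem-shell}
In case {\rm(C)} there is a set $\cS\subset\{|z_1|+|z_2|\le CD\}$ such that
\begin{equation}\label{shell}
F_2\le C\one_\cS+M^C\sigma\,\omega_R\otimes\omega_R,\qquad\int_{\cS\cap\{|y|\le2r\}}|u|\,dz_1dz_2\le Cr^3D^{3/2}\log^{14}N .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\log^2N$ and $\cE=|u|^2/4+w_N(y)/(N-1)$. Since $|w_N|\le CND$, we have $|u|^2\le4|\cE|+CD$. By the choice of $r_0$, $|\cE|\le C$ on the support of $F_2(0)$. Define
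\[
\cS=\{|z_1+z_2|\le C\ell,\quad|\cE|\le\ell\sqrt D,\quad|y|\le C\sqrt D\}.
\]
The value $\Phi_2(t,z)$ is the expectation of $F_2(0)$ at the endpoint of the backward two-particle diffusion started from $z$. The pair force does not affect $z_1+z_2$ or $\cE$. As long as $|\cE|\le D$, the drift of $\cE$ is $O(\sqrt D)$ and its quadratic variation grows at rate $O(D)$. So, outside an event of probability $Ce^{-c\ell^2}$, the Brownian paths are bounded by $\ell$, and $\cE$ changes by at most $\ell\sqrt D/2$ on any time interval on which $|\cE|\le D$.

Outside that event, a path that ends in the support of $F_2(0)$ has $|\cE|\le\ell\sqrt D$ and $|u|\le C\sqrt D$ throughout. It must therefore start in $\cS$. Hence $\Phi_2\le C\one_\cS+\sigma$. The first claim now follows from Proposition \ref{prop-marg} for $|z_1|,|z_2|\le R$, and from \eqref{obstacle} elsewhere.

For fixed $y$, the admissible $u\in\RR^3$ satisfy $|u|\le C\sqrt D$, and $|u|^2$ lies in an interval of length $8\ell\sqrt D$. They fill a volume at most $C\ell D$, while $z_1+z_2$ fills a volume at most $C\ell^6$. This gives the second claim.
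\end{proof}

The kernel that produces entropy is $\Psi=K_{12}\cdot\nabla_1\log g_1$, which satisfies $|\Psi|\le CN^\epsilon\sk$. We split it as $\Psi=\Psi^\flat+\Psi^\sharp$, where $\Psi^\flat=\chi\Psi$ and
\[
\chi=\one_{|y|\ge\rho_0}\quad\text{in case (S)},\qquad\chi=\chi_0(N\varrho^2\sm/D)\quad\text{in case (C)}.
\]
The radius $\rho_0=M^{-C_3}$ is fixed in the next proof.

\begin{lemma}\label{lem-sharp}
We have $N\int_0^T|\langle\Psi^\sharp,G_2\rangle|\,dt\le D^C$.
\end{lemma}

\begin{proof}
In case (S), the proof of \eqref{km} gives
\[
\iint_{|y|\le\rho_0}\frac{|K_{12}|^2}{\sm_{12}}\,\omega_R\otimes\omega_R\la\rho_0^{d-1-2\alpha}.
\]
By \eqref{Gn}, the quantity to be estimated is $\la\rho_0^{(d-1)/2-\alpha}$. We choose $C_3$ so that this bound is at most $1$.

In case (C), $N\varrho^2\sm\le2D$ on the support of $\Psi^\sharp$. Hence $N|\Psi^\sharp|\le CD^2\sk^2/\sm$. We use $|G_2|\le F_2+F_1\otimes g+g\otimes F_1+g\otimes g$, and we conclude by \eqref{km} and \eqref{shell}.
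\end{proof}

\subsection{Dispersion}

\begin{lemma}\label{lem-disp}
There is $\tau_0>0$ with the following property. Let $0<\tau\le\tau_0$, and let $(X,V)$ be the mean-field diffusion at time $s+\tau$, started from $(x,v)$ at time $s$. For $p,p'\in\RR^d$ and $0\le\beta\le d$,
\begin{align}
\EE\int(|p-X|+r)^{-\beta}\omega_L\,dv&\le CL^C\log N\;e^{-|x|/2L}\,(|p-x|+\tau+r)^{-\beta},\label{disp1}\\
\EE\int(|p-V|+r)^{-d}\omega_L\,dv&\le CL^C\log N\;e^{-|x|/2L},\label{disp2}\\
\EE\iint\sk(p'-x)\,\sk(p-X)\,\omega_L\,dx\,dv&\le CL^C\log N\;(\tau+r)^{-1}.\label{mixing}
\end{align}
\end{lemma}

\begin{proof}
Fix the Brownian path. For small $\tau_0$ we have $X=x+\tau(v+\zeta)$ and $V=v+\zeta'$, where
\[
|\zeta|+|\zeta'|\le C(1+\sup|W|),\qquad|\nabla_v\zeta|+|\nabla_v\zeta'|\le1/2 .
\]
We may therefore integrate in $v+\zeta$ or in $v+\zeta'$. The cost is a factor $Ce^{C\sup|W|}$, which has finite expectation. This proves \eqref{disp2}.

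For \eqref{disp1}, put $b=p-x$ and $\rho=|b|+\tau+r$. We must bound $\int(|b-\tau v|+r)^{-\beta}e^{-|v|/2L}dv$. The region $|b-\tau v|+r\ge\rho/4$ contributes at most $CL^d\rho^{-\beta}$. In the complementary region $\tau(1+|v|)\ge\rho/2$, so $e^{-|v|/2L}\le C(L\tau/\rho)^{d+1}$. The integral of the other factor over that region is at most $C\tau^{-d}\rho^{d-\beta}\log(2\rho/r)$. Since $(\tau/\rho)\log(2\rho/r)\le C\log N$, we obtain \eqref{disp1}.

Finally, \eqref{mixing} follows from \eqref{disp1} with $\beta=0$ and $\beta=(d+1)/2$. Indeed, by rearrangement we may take $p=p'=0$ in the remaining integral, and $\int|x|^{-\beta}(|x|+\tau+r)^{-\beta}dx\le C(\tau+r)^{-1}$ for $\beta=(d+1)/2$.
\end{proof}

\subsection{The corrector}

Let $0\le t_1<t\le T$ with $t-t_1\le\tau_0$. For $s\in[t_1,t]$, define
\begin{equation}\label{defh}
h(s,z_1,z_2)=\EE\int_s^t\Psi^\flat(s',Z^1_{s'},Z^2_{s'})\,ds',\qquad\tilde h=Q_1^*Q_2^*h .
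\end{equation}
Here $Z^i=(X^i,V^i)$ are independent mean-field diffusions started from $z_i$ at time $s$. We write $\|\cdot\|_\op$ for the norm of a kernel as an operator on $L^2(g(s))$, and
\[
[\psi]_L^2=\sup_{z_1}\int\psi^2\omega_L(z_2)\,dz_2+\sup_{z_2}\int\psi^2\omega_L(z_1)\,dz_1 .
\]

\begin{lemma}\label{lem-h}
Uniformly in $s\in[t_1,t]$, and with a constant $C$ that does not depend on $\tau_0$,
\begin{equation}\label{h1}
\|h\|_\op\le C\tau_0,\qquad\|h\|_\infty\le ND^{-1/4},\qquad[h]_L^2+\iint\sk\,|h|\,\omega_L\otimes\omega_L\le D^CL^C .
\end{equation}
Moreover,
\begin{equation}\label{h2}
\nu\int_{t_1}^t\!\iint|\nabla_vh|^2\,\omega_R\otimes\omega_R\la1,\qquad N\Big|\int_{t_1}^t\langle\tilde h,\cI_2F_2\rangle\,ds\Big|\le D^C .
\end{equation}
\end{lemma}

\begin{proof}
By Jensen's inequality, the mean-field transition operator is a contraction from $L^2(g(s'))$ to $L^2(g(s))$. So the operator bound follows from \eqref{bilinear}.

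In case (S) we have $\|\Psi^\flat\|_\infty\la1$. In case (C) we have $|\Psi^\flat|\le CND^{-1/2}\sm$, and It\^o's formula for $\varphi(Z^1-Z^2)$, together with \eqref{mult}, gives $\EE\int_s^t\sm\,ds'\le C\log N$. This proves the bound on $\|h\|_\infty$.

Next,
\[
h^2\le CD\;\EE\iint_{s<s'<s''<t}\sk(X^1_{s'}-X^2_{s'})\,\sk(X^1_{s''}-X^2_{s''})\,ds'ds'' .
\]
Fix the path $Z^1$ and integrate against $\omega_L(z_2)$. At time $s'$, the distribution of $Z^2$ has density at most $C\omega_{CL}$. The Markov property and \eqref{mixing} bound the result by $CDL^C\log^2N$. The roles of the two particles can be exchanged. The last integral in \eqref{h1} is bounded in the same way, with $s'=s$.

The function $h$ solves the backward equation of $(Z^1,Z^2)$ with source $\Psi^\flat$, and $h(t)=0$. Multiplying that equation by $h\,\omega_R\otimes\omega_R$ and using \eqref{h1} with $L=2R$ gives the first bound in \eqref{h2}.

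For the second bound, we integrate by parts. We estimate $\langle K_{12}\cdot\nabla_1\tilde h,F_2\rangle$; the term with $\nabla_2$ is treated in the same way. Note that $\nabla_1\tilde h=\nabla_1h-\int\nabla_1h\,g_2\,dz_2$.

\medskip\noindent\emph{Case {\rm(S)}.}
The transition operator over a time $\tau$ maps functions bounded by $1$ to functions whose velocity gradient is bounded by $C(\nu\tau)^{-1/2}$. Indeed, a unit shift of the initial velocity can be cancelled by time $\tau$ through a Cameron--Martin shift of that size; see \cite{GW}. Hence $\|\nabla_1\tilde h\|_\infty\la\nu^{-1/2}$. We write
\[
F_2-F_0\,g\otimes g=G_2+G_1\otimes g+g\otimes G_1 .
\]
By \eqref{Gn} and \eqref{km}, the integral of this difference against $\sk$, in absolute value and over time, is $\la N^{-1/2}$. It thus contributes $\la\sigma$. The remaining term is $-F_0\iint\Psi\,\tilde h\,g\otimes g$, which is at most $D^C$ by \eqref{h1}.

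\medskip\noindent\emph{Case {\rm(C)}.}
Here $|\nabla_y\log(\varrho^2\sm)|\le C/\varrho$ and $|\nabla_u\log\sm|\le C/(|u|+r)$. Together with \eqref{gbounds}, this gives
\[
|\nabla_x\Psi^\flat|\le CD(\varrho^{-3}+\varrho^{-2}),\qquad|\nabla_v\Psi^\flat|\le CD\varrho^{-2}\big(1+(|u|+r)^{-1}\big).
\]
Since $|\nabla_1X^1_{s+\tau}|\le C\tau$ and $|\nabla_1V^1_{s+\tau}|\le C$, we get
\[
|\nabla_1h|\le CD\;\EE\int_0^{t-s}\Big(\frac\tau{\varrho^3}+\frac1{\varrho^2}+\frac1{\varrho^2(|u|+r)}\Big)(Z^1_{s+\tau}-Z^2_{s+\tau})\,d\tau .
\]
Fix $Z^1$ and integrate in $v_2$. We use \eqref{disp1} for the first two terms. For the third, we use H\"older's inequality with exponents $3/2$ and $3$, and then \eqref{disp1} and \eqref{disp2}. The result is
\[
\int|\nabla_1h|\,\omega_L(z_2)\,dv_2\le D^CL^Ce^{-|x_2|/2L}\;\EE\int_0^{t-s}\big(|X^1_{s+\tau}-x_2|+\tau+r\big)^{-2}d\tau .
\]
Integrating in $x_2$ as in the proof of \eqref{mixing}, we find
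\[
\sup_{z_1}\int\sk\,|\nabla_1h|\,\omega_L(z_2)\,dz_2\le D^CL^C .
\]
Since $\sk\ge1$, the same bound holds for $\tilde h$. By \eqref{shell}, $F_2\le C\omega_D\otimes\omega_D+M^C\sigma\,\omega_R\otimes\omega_R$. Hence $\iint\sk\,|\nabla_1\tilde h|F_2\le D^C$, as claimed.
\end{proof}

\section{Entropy estimate}\label{sec-ent}

In this section we show that little mass is killed. Let
\[
H(t)=\int\Big(F\log\frac FP-F+P\Big)\ge0 .
\]
We will use that $\int F\log_+(F/P)\le H+1$ and $\int F\log(F/(F_0P))\le H$.

\begin{proposition}\label{prop-ent}
We have $\sup_{[0,T]}H\le D^C$ and $\int_0^T\!\int\kappa\le D^C/M$.
\end{proposition}

\subsection{Linear and quadratic statistics}

Suppose that $\|\psi\|_\infty\le D^CN^{-1/2}$. Then $N\langle\psi,G_1\rangle=\int UF$ with $U=\sum_aQ_a^*\psi(z_a)$. Hoeffding's lemma gives $\log\int e^{\pm U}P\le D^C$, so the entropy inequality yields
\begin{equation}\label{linear}
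N|\langle\psi,G_1\rangle|\le H+D^C .
\end{equation}
We need a counterpart for unbounded two-particle kernels. It is here that the bounds on all the marginals are used.

\begin{lemma}\label{lem-quad}
Let $\eta>0$ be independent of $N$, and let $\psi(z_1,z_2)$ satisfy
\[
\|\psi\|_\op\le\eta,\qquad\|\psi\|_\infty\le\eta N,\qquad\|\psi\|_{L^2(g\otimes g)}\le D^C,\qquad[\psi]_R\la1 .
\]
There is a constant $C_4$, depending only on $d$ and $\alpha$, such that for $\pi\in\{F,\kappa\}$ and large $N$,
\[
N|\langle\psi,Q_1Q_2\pi_2\rangle|\le\int\Big(C_4\,\eta\log_+\frac FP+D^C\Big)\pi+\frac1N .
\]
\end{lemma}

\begin{proof}
The kernel $\tilde\psi=Q_1^*Q_2^*\psi$ satisfies the same bounds, with $4\eta$ in place of $\eta$. Take disjoint blocks $I,J$ of $N'=\lfloor N/2\rfloor$ particles, and set
\[
\cY(z)=\frac N{N'^2}\sum_{j\in J}\tilde\psi(z,z_j),\qquad U=\sum_{i\in I}\cY(z_i).
\]
Then $N\langle\psi,Q_1Q_2\pi_2\rangle=\int U\pi$, $|U|\le C\eta N^2$, and $\pi\le N^CF$. It thus suffices to prove that
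\begin{equation}\label{pointwise}
|U|\le C_4\,\eta\log_+(F/P)+D^C
\end{equation}
outside a set of $F$-measure $O(N^{-C_5})$, for a suitably large $C_5=C_5(d,\alpha)$.

\medskip\noindent\emph{Step 1: no particle has many partners.}
Write $\tilde\psi=\psi'+\psi''$ with $\psi'=\tilde\psi\,\one_{|\tilde\psi|\le N^{3/4}}$. We have $|\int\psi'g_2\,dz_2|=|\int\psi''g_2\,dz_2|\la N^{-3/4}$. By Bernstein's inequality, the contribution of $\psi'$ to each $\cY(z_i)$ is $\la N^{-1/4}$ outside a set of $P$-measure $2Ne^{-M^2}$. By \eqref{obstacle}, that set is negligible for $F$.

For each $z_1$, the set $\{|z_2|\le R:\psi''(z_1,z_2)\ne0\}$ has Lebesgue measure $\la N^{-3/2}$. Fix an integer $m$. Since $F_{m+1}\le A^{m+1}$, the configurations in which some $i$ has $m$ partners $j$ with $\psi''(z_i,z_j)\ne0$ have $F$-measure at most
\[
CR^{2d}N^{m+1}(M^CN^{-3/2})^m\le CN^{2-m/3}.
\]
Take $m\ge3(C_5+2)$ and $\theta=20m\eta$. Then the complement of $\Omega=\{\max_{i\in I}|\cY(z_i)|\le\theta\}$ has $F$-measure $O(N^{-C_5})$.

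\medskip\noindent\emph{Step 2: tails under $P$.}
We use Talagrand's inequality \cite{Bousquet} in the following form. For independent centered vectors $X_j$ in a Hilbert space, with $\|X_j\|\le b$,
\[
\Big\|\sum_jX_j\Big\|\le2\,\EE\Big\|\sum_jX_j\Big\|+C\sqrt{\mathsf vx}+Cbx,\qquad\mathsf v=\sup_{\|e\|=1}\sum_j\EE\langle e,X_j\rangle^2,
\]
with probability at least $1-e^{-x}$. We apply it to $\cY\in L^2(g)$, for which $\mathsf v\le C\eta^2/N$ and $b\la1/N$. For $1\le x\le M^2$ we obtain, outside a set of $P$-measure $e^{-x}$,
\[
\sqrt N\,\|\cY\|_{L^2(g)}\le D^C+C\eta\sqrt x .
\]
Condition on such a configuration of the block $J$. On $\Omega$ we have $U=\sum_{i\in I}\cY'(z_i)$ with $\cY'=\cY\,\one_{|\cY|\le\theta}$. Since $\cY$ is centered,
\[
N\Big|\int\cY'g\Big|\le\frac N\theta\,\|\cY\|^2_{L^2(g)}\le D^C+C\eta x .
\]
Bernstein's inequality for $\cY'$ now gives
\[
P\big(\Omega\cap\{|U|>C_4\eta x+D^C\}\big)\le3e^{-x},\qquad1\le x\le M^2,
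\]
where $C_4$ depends only on $m$.

\medskip\noindent\emph{Step 3.}
For an integer $0\le j\le M+1$, we have $F\le e^{j+1}P$ on the set $\{j\le\log_+(F/P)<j+1\}$. We apply Step 2 with $x=j+\log^2N$ and sum over $j$. This shows that \eqref{pointwise} holds on $\Omega$, outside a set of $F$-measure $CMe^{-\log^2N}$.
\end{proof}

\subsection{Closing of the entropy bound}

\begin{proof}[Proof of Proposition \ref{prop-ent}]
Let $p(t)=\int_0^t\!\int\Lambda(F-e^MP)_+$. By \eqref{lambda} and $F_2\le A^2$,
\begin{equation}\label{softkill}
\int_0^T\!\!\int\lambda(F+P)\le C/M .
\end{equation}
The entropy identity for \eqref{killed} reads
\[
\frac{dH}{dt}+\nu\int F\Big|\nabla_v\log\frac FP\Big|^2=-\int\cV F-\int\kappa\log\frac FP .
\]
We have $\log(F/P)\ge M$ wherever the first part of $\kappa$ is nonzero, and $-F\log(F/P)\le P$ everywhere. Hence
\begin{equation}\label{ent1}
H(t)+M\big(p(t)-p(t_1)\big)\le H(t_1)+\Big|\int_{t_1}^t\!\!\int\cV F\Big|+1 .
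\end{equation}
Expanding $F_2$ in cumulants, and using $\int\nabla_1g_1\,dv_1=0$ and $\int G_2\,dz_2=0$, we find
\[
\int\cV F=N\langle\Psi^\flat,G_2\rangle+N\langle\Psi^\sharp,G_2\rangle+N\big\langle(K_N\star\rho_g-E)\cdot\nabla_v\log g,\,G_1\big\rangle .
\]
The second term is controlled by Lemma \ref{lem-sharp}, and the third by \eqref{linear}.

For the first term, let $t-t_1\le\tau_0$ and test \eqref{eqG}, with $k=0$ and $n=2$, against the corrector \eqref{defh}. This gives
\begin{align*}
\int_{t_1}^t\langle\Psi^\flat,G_2\rangle\,ds={}&\langle h,G_2\rangle(t_1)-\int_{t_1}^t\langle h,Q_1Q_2\kappa_2\rangle\,ds-\int_{t_1}^t\langle\tilde h,\cI_2F_2\rangle\,ds\\
&+\sum_{a=1,2}\int_{t_1}^t\big(\langle\nabla_ah,j_a\rangle-\langle h,\nabla_ag_a\cdot j_a'\rangle\big)\,ds .
\end{align*}
We estimate $N$ times each term on the right.

By \eqref{h1}, Lemma \ref{lem-quad} applies to $h$ with $\eta=C\tau_0$. We decrease $\tau_0$ so that $C_4\eta\le1/4$. The first term then contributes at most $H(t_1)+D^C$. Since $\log_+(F/P)\le M+1$ and $\int_0^T\!\int\kappa\le1$, \eqref{softkill} shows that the second term contributes at most
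\[
\tfrac12M\big(p(t)-p(t_1)\big)+D^C .
\]
The third term contributes at most $D^C$, by \eqref{h2}. By \eqref{h2}, \eqref{flux} and \eqref{Gn}, the terms with $j_a$ contribute $\la N\nu^{-1/2}N^{-3/2}\le\sigma$.

It remains to treat $j_1'$, the term $j_2'$ being symmetric. We have $\langle h,\nabla_1g_1\cdot j_1'\rangle=c_2\langle\psi,G_2\rangle+\langle\psi_1,G_1\rangle$, where
\[
\psi(z_*,z_2)=\int h\,\nabla_1g_1\cdot K_{1*}\,dz_1,\qquad\psi_1(z_2)=\int h\,\nabla_1g_1\cdot e_2(x_1)\,dz_1 .
\]
By \eqref{h1} and \eqref{gbounds}, $|\psi_1|\le D^CN^{-1/2}$, so \eqref{linear} applies to $\psi_1$.

The kernel $\psi$ is obtained from $h$ by an integral operator acting on the first variable. This operator is bounded on $L^2(g)$ by \eqref{bilinear}. It maps $L^2(g)$ to $L^2(\omega_R)$ with norm $\la1$, by the same argument. Also, $\sup_{z_*}\int|\nabla_1g_1||K_{1*}|\,dz_1\le C$. Hence $\psi$ inherits from $h$ the hypotheses of Lemma \ref{lem-quad}, with $\eta=C$. The terms with $j_a'$ therefore contribute at most $C\int_{t_1}^tH+D^C$.

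Inserting these bounds into \eqref{ent1}, we obtain, for $0\le t-t_1\le\tau_0$,
\[
H(t)+\tfrac12M\big(p(t)-p(t_1)\big)\le2H(t_1)+C\int_{t_1}^tH\,ds+D^C .
\]
We have $H(0)\le C$, and $\tau_0$ does not depend on $N$. Gr\"onwall's inequality on finitely many consecutive intervals gives $H+Mp\le D^C$ on $[0,T]$. Together with \eqref{softkill}, this proves the proposition.
\end{proof}

\section{Proofs of the main theorems}\label{sec-final}

\subsection{Proof of Theorem \ref{theo-unif}}

Run \eqref{Nsys} with $K_N$ in place of $K$. Kill the trajectory at time $0$ if two particles are closer than $r_0$, and afterwards at the bounded rate $\kappa/F$. By uniqueness for the linear equation, $F(t)$ is the density of the surviving trajectories. By Proposition \ref{prop-ent}, the probability of being killed before time $T$ is
\[
1-F_0(T)\le CN^2r_0^d+D^C/M\le CM^{-1/2}.
\]

On a surviving trajectory, all initial distances are at least $2r$. If some pair reaches distance $r$, then $\int_0^T|u|\,\one_{|y|\le2r}\,dt\ge r$ for that pair. So the probability of surviving and reaching distance $r$ is at most
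\[
\frac{N^2}r\int_0^T\!\!\iint_{|y|\le2r}|u|\,F_2 .
\]
In case (S), this is $\la N^2r^{d-1}\le N^{-1}$, because $F_2\le A^2$. In case (C), Lemma \ref{lem-shell} bounds it by
\[
CN^2r^2\big(D^{3/2}\log^{14}N+M^C\sigma\big)\le CD^{-1/2}\log^{14}N .
\]

Put $c=\epsilon/2$. With probability at least $1-CN^{-c}$, the trajectory survives and all distances stay larger than $r$. Until the first time a distance equals $r$, the truncated and the original systems have the same law. This proves the claim on collisions, and it shows that
\begin{equation}\label{TV}
\sup_{t\le T}\|F_N(t)-F(t)\|_{L^1}\le CN^{-c}.
\end{equation}

The probability density $F/F_0$ has relative entropy at most $2H\le M$ with respect to $P$. By subadditivity of the entropy and Pinsker's inequality,
\[
\|F_k/F_0-g^{\otimes k}\|_{L^1}\le C\sqrt{kM/N}.
\]
Since $\|g-f\|_{L^1}\le2/N$, this and \eqref{TV} give \eqref{unifconv}. By Hoeffding's inequality, the event in \eqref{empirical} has $P$-measure at most $2e^{-M^2/8}$. So \eqref{empirical} follows from \eqref{obstacle} and \eqref{TV}. \qed

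\subsection{Proof of Theorem \ref{theo-main}}\label{sec-visc}

We now write $f^0$ for the Vlasov solution and $E^0$ for its field, which lies in $L^\infty(0,T;W^{2,\infty})$. We may assume that $\nu$ is small, since \eqref{mainconv} is trivial otherwise. We claim that \eqref{VFP} has a solution $f$ on $[0,T]$ with
\begin{equation}\label{visc}
\|E\|_{L^\infty W^{2,\infty}}\le C,\qquad\sup_{t\le T}\|f(t)-f^0(t)\|_{L^1}\le C\nu .
\end{equation}

Let $\tilde E$ be a field with $\|\tilde E\|_{L^\infty W^{1,\infty}}\le\|E^0\|_{L^\infty W^{1,\infty}}+1$. Let $\tilde f$ solve the linear equation with field $\tilde E$, diffusion $\nu$ and datum $f_0$, and set $\mathcal N\tilde E=K\star\rho_{\tilde f}$. The stochastic flow representation and Duhamel's formula give, for a constant $L$,
\begin{gather*}
|\tilde f|+|\nabla\tilde f|\le C\omega_L,\qquad|\nabla^2\tilde f(t)|\le C\omega_L\Big(1+\int_0^t\|\nabla^2\tilde E\|_\infty\Big),\\
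|\tilde f-f^0|(t)\le C\omega_L\Big(\nu+\int_0^t\|\tilde E-E^0\|_\infty\Big).
\end{gather*}
For two such fields, they also give $\|\mathcal N\tilde E-\mathcal N\hat E\|_\infty(t)\le C\int_0^t\|\tilde E-\hat E\|_\infty$.

For $C'$ large, consider the fields that satisfy
\[
\|\tilde E(t)\|_{W^{2,\infty}}\le C'e^{C't},\qquad\|\tilde E(t)-E^0(t)\|_\infty\le C'\nu\,e^{C't}.
\]
By interpolation they are within $O(\sqrt\nu)$ of $E^0$ in $W^{1,\infty}$, so the bounds above apply to them when $\nu$ is small. Those bounds show that $\mathcal N$ preserves this set, and that the Picard iterates converge uniformly. The limit proves \eqref{visc}.

We apply Theorem \ref{theo-unif} to $f$ with $\mu=(1-\delta)/2$, and we may assume that $c\le\mu$. Then
\[
\sqrt{kN^{\mu-1}}\le N^{-c}+kN^{c+\mu-1}\le N^{-c}+k\nu .
\]
By \eqref{visc}, $\|f^{\otimes k}-(f^0)^{\otimes k}\|_{L^1}\le Ck\nu$. Hence \eqref{unifconv} implies \eqref{mainconv}. \qed

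\end{document}
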